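# The thermal mass decides the high-temperature phase of Φ⁴₃

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the continuum quantum field theory of $n$ scalar fields in $2+1$ dimensions at temperature $T$, with any positive definite quartic interaction and any mass term. If the one-loop thermal mass matrix is positive definite, symmetry is restored at high temperature, and the theory has a screening mass of order $\sqrt{T\log T}$ whose exact asymptotics we find. If the matrix has a negative eigenvalue then, for generic interactions, symmetry is spontaneously broken at all sufficiently high temperatures. In particular, we construct a two-field model that is ordered at every temperature. The proofs are non-perturbative.

## 1. Introduction

### 1.1 Previous results

Drago, Hack and Pinamonti [DHP] constructed KMS states for massless interacting scalar fields. They moved a "virtual mass" from the interaction into the free theory and applied the massive construction of Fredenhagen and Lindner [FL]. Their motivation was the belief that a hot theory generates a *thermal mass*, and they expect uniqueness "in the absence of phase transitions". Their states are formal power series, so they cannot show whether a mass is generated or which phase the theory is in.

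These questions are old. Kirzhnits and Linde [KiL], Dolan and Jackiw [DJ] and Weinberg [W] predicted that a positive thermal mass restores symmetry. Weinberg also observed that, with several fields, the thermal mass can be negative, so that order might never melt. The best previous results that I know are the following.

* Non-perturbative thermal states exist in $1+1$ dimensions [HK, GJ], where there is no order at $T>0$.
* For $\Phi^4_3$, a mass gap is known at weak coupling [FO], and a broken phase is known [FSS, CGW]. These results concern the vacuum. "Temperature" in that literature is a parameter of the potential.
* Order at arbitrarily high temperature in ultraviolet complete theories has been derived by the methods of theoretical physics [C+, HRS, KP]. Nonconformal examples in $2+1$ dimensions with only two fields appear in [S]. I claim no priority for that prediction.
* Mathematical proofs of order at arbitrarily high temperature exist for classical lattice models with unbounded spins [ANRS].

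To my knowledge, neither restoration nor persistence of order at high temperature has been proved for a continuum quantum field theory in more than one space dimension. We prove both in $2+1$ dimensions. In $3+1$ dimensions the one-component continuum limit is Gaussian [ADC].

### 1.2 The model

Let $P$ be a homogeneous quartic polynomial on $\mathbb R^n$ with $P(v)>0$ for $v\ne0$. Let $Q$ be any real quadratic form. We write $q''$ for the Hessian of a quadratic form $q$. Define the quadratic forms
$$\Theta=\tfrac12\sum_i\partial_i^2P,\qquad R=\tfrac1{12}\sum_{i,j,k}(\partial_i\partial_j\partial_kP)^2 .$$
We call $\Theta''$ the *thermal mass matrix*.

Let $\beta=1/T$ and $\Lambda=(a\mathbb Z/\beta\mathbb Z)\times(a\mathbb Z/L\mathbb Z)^2$, where $\beta/a$ and $L/\beta$ are powers of $2$. On a lattice, $\int$ means $a^3\sum$. Let $G_a$ be the Green function of $1-\Delta$ on $a\mathbb Z^3$. The lattice measure on fields $\Phi:\Lambda\to\mathbb R^n$ has density proportional to
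$$\exp\Big(-\int_\Lambda \tfrac12|\nabla\Phi|^2+\big(P+Q-G_a(0)\,\Theta+({\textstyle\int} G_a^3)\,R\big)(\Phi)\Big).\tag{1}$$
These are the usual vacuum counterterms, and **they do not depend on the temperature**. Since $Q$ is arbitrary, massless and tachyonic mass terms are included.

Extend $\Phi$ to be constant on the cells $x+[0,a)^3$. For compactly supported $f\in L^2(\mathbb R^2;\mathbb R^n)$ put $\Phi(x_0,f)=\int\Phi(x_0,\mathbf x)\cdot f(\mathbf x)\,d\mathbf x$. A **thermal state** $\nu$ is any limit of the finite-dimensional distributions of these variables along a sequence with $a\to0$ and $L\to\infty$.

**Proposition 1.** *For all $P$, $Q$ and $T>0$, every such sequence has a convergent subsequence. Every thermal state has all moments, is stochastically continuous, and is translation invariant. It is invariant under the common orthogonal symmetries of $P$ and $Q$. It is reflection invariant and reflection positive in all three directions.*

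By the Klein–Landau reconstruction theorem [KL, GJ], a periodic process with these properties defines a $\beta$-KMS state of a quantum dynamical system.

The **order parameter** is the $L^2(\nu)$ limit
$$\bar\Phi=\lim_{r\to\infty}r^{-2}\int_{[0,r]^2}\Phi(x_0,\mathbf x)\,d\mathbf x .$$
It does not depend on $x_0$, by (13) below. Its spectral projections are therefore time-invariant elements of the abelian time-zero algebra. They are central, so they split the KMS state into disjoint KMS states. If $\bar\Phi\ne0$, the symmetry $\Phi\to-\Phi$ is spontaneously broken, and we call $\nu$ *ordered*.

The **screening mass** $\mu(\nu)$ is the supremum of all $\gamma\geq 0$ for which there is a constant $c$ with
$$|\mathrm{Cov}_\nu(O_1,O_2)|\le c\,e^{-\gamma d}\|O_1\|_\infty\|O_2\|_\infty$$
whenever $O_1$ depends on the field in $\{x_1\le0\}$ and $O_2$ on the field in $\{x_1\ge d\}$. If $\mu(\nu)>0$, then $\nu$ is mixing and $\bar\Phi=0$.

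### 1.3 Results

Put $m_T=\sqrt{T\log T/4\pi}$.

**Theorem A.** *Fix $P$ and $Q$. The following hold as $T\to\infty$, uniformly over thermal states $\nu$.*

1. *(Restoration.) If $\Theta''$ is positive definite with least eigenvalue $\omega^2$, then*
$$\mu(\nu)=(\omega+o(1))\,m_T .$$
2. *(Non-restoration.) Suppose that $\Theta''$ has a negative eigenvalue and that the set $\mathcal M$ of minimisers of $P+\Theta$ is finite. Then $0\notin\mathcal M$, and $\operatorname{dist}(\bar\Phi/m_T,\mathcal M)\le o(1)$ almost surely. Hence $\nu$ is ordered at all sufficiently high temperatures.*

For $P=\frac\lambda4|v|^4$, part 1 gives $\mu^2\sim(n+2)\lambda T\log T/4\pi$. The finiteness assumption in part 2 is generic. It holds whenever $\nabla P$ has no nonzero complex zero, because then $\nabla(P+\Theta)=0$ has no solution at infinity.

Theorem A is the case $m=m_T$, $q_*=\Theta$ of the next result.

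**Theorem B.** *Fix $P$. Consider a sequence of parameters $(Q,T,m)$ such that*
$$m\to\infty,\qquad T\log_+T\le4\pi m^2,\qquad m^{-2}\Big(Q+\frac{T\log_+T}{4\pi}\,\Theta\Big)\to q_* .\tag{2}$$
*For each term of the sequence let $\nu$ be any thermal state.*

1. *Suppose that $q_*''$ is positive definite with least eigenvalue $\omega^2$, and that $T\ge m$. Then $\mu(\nu)/m\to\omega$. Moreover, $\sqrt T\int_0^\beta\Phi(x_0,\cdot/m)\,dx_0$ converges in finite-dimensional distributions to the centred Gaussian field on $\mathbb R^2$ with covariance $(q_*''-\Delta)^{-1}$.*
2. *For any $q_*$, let $\mathcal M$ be the set of minimisers of $U=P+q_*$. Let $\widehat{\mathcal M}$ be the union of the convex hulls of its connected components. Then $\operatorname{ess\,sup}\operatorname{dist}(\bar\Phi/m,\widehat{\mathcal M})\to0$.*

**Corollary C.** *In (i)–(iii), let $n=2$ and $P=\lambda(v_1^4-8v_1^2v_2^2+20v_2^4)$ with $\lambda>0$.*

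(i) *For every $Q$ and all large $T$, every thermal state is a mixture $\frac12(\nu_++\nu_-)$ of disjoint KMS states with $\nu_\pm(\Phi_1)=\pm(1+o(1))m_T$.*

(ii) *If $Q=\rho\Theta$ with $\rho$ large, the theory is ordered at **every** temperature $T>0$.*

(iii) *If $Q=\frac12\rho|v|^2$ with $\rho$ large, then $\mu(\nu)>0$ at $T=\sqrt\rho$. By (i), this theory orders when it is heated.*

(iv) *Let $n=1$, $Q=-\rho\Theta$ and $0<\delta<1$, with $\rho$ large. The theory is ordered if $T\log_+T\le(1-\delta)4\pi\rho$, and $\mu(\nu)>0$ if $T\log_+T\ge(1+\delta)4\pi\rho$.*

*Proof.* For the two-field model, $\Theta=\lambda(-2v_1^2+112v_2^2)$ and
$$(P+\Theta)/\lambda=(v_1^2-4v_2^2-1)^2+4v_2^4+104v_2^2-1 .$$
So $\mathcal M=\{(\pm1,0)\}$, which gives (i).

If one of the other claims failed, it would fail along a sequence with $\rho\to\infty$. Take $m^2=\rho+T\log_+T/4\pi$ in (ii) and (iv), and $m=\sqrt\rho$ in (iii). Along a subsequence, (2) holds with $q_*=\Theta$ in (ii), with $q_*=\frac12|v|^2$ in (iii), and with $q_*$ a nonzero multiple of $\Theta$ of the appropriate sign in (iv). Theorem B gives a contradiction. ∎

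**Scope.** The results hold for every continuum limit point. I do not prove that the limit is unique, or the Wightman axioms for the corresponding vacuum theory. Theorem A leaves open the borderline case where $\Theta''\ge0$ is singular.

**Method.** As in [DHP], we move a virtual mass $m$ into the covariance. The theory then becomes semiclassical, with effective potential $U$ (§2). We control the ultraviolet problem by a version of the variational method of Barashkov and Gubinelli [BG], uniformly in the temperature, the volume and the lattice spacing (§3).

Order follows from chessboard estimates and a Peierls argument in the spirit of [GJS] (§4). For the mass, we compute a ratio of partition functions on tori of fixed size and apply the purity bootstrap from the proof of the Haldane gap [O] (§5). This avoids both cluster expansions and correlation inequalities.

## 2. Rescaling

Fix a sequence satisfying (2). Put $\Phi(x)=m\psi(mx)$ and
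$$\hbar=1/m,\qquad\epsilon=m/T,\qquad\epsilon_*=\min(1,\epsilon),\qquad g=\hbar/\epsilon_*=\max(1/m,\,T/m^2).$$
By (2), $g\to0$, and we assume $g\le1$. The law $\nu_\Lambda$ of $\psi$ has density proportional to
$$\exp\Big(-\frac1\hbar\int_\Lambda\tfrac12|\nabla\psi|^2+\mathcal V(\psi)\Big),\qquad \mathcal V=P+m^{-2}\big(Q-G_a(0)\Theta+({\textstyle\int}G_a^3)R\big).\tag{3}$$
Here $\Lambda$ now denotes the rescaled torus, with time period $\epsilon$. We allow unequal spatial periods $L_1,L_2\ge4$ in $\epsilon2^{\mathbb Z}$.

**Convention.** The symbols $\lesssim$ and $o(1)$ refer to the sequence (2). They are uniform in $L_1,L_2$, and in all rescaled lattice spacings below a threshold. This threshold is at most $1$, may depend on the term of the sequence, and tends to $0$.

Let $C$ be the Green function of $1-\Delta$ on $\Lambda$, and let $\sigma=\hbar^2\int_\Lambda C^3$. Colons denote Wick ordering with respect to $\hbar C$.

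**Lemma 2.** *$\mathcal V={:}P+\sigma R+q_*+q_\Lambda{:}+\mathrm{const}$, where the quadratic form $q_\Lambda$ is $o(1)$.*

*Proof.* Since ${:}P{:}=P-\hbar C(0)\Theta+\mathrm{const}$,
$$m^2(q_*+q_\Lambda)=Q+\big(mC(0)-G_a(0)\big)\Theta+\Big(\int G_a^3-\int_\Lambda C^3\Big)R .$$
Write $C=\sum_yC^\infty(\cdot+y)$, where $y$ runs over the period lattice and $C^\infty$ is the Green function on the infinite rescaled lattice. It is standard that $0\le C^\infty(x)\lesssim|x|^{-1}e^{-c|x|}$, and that $C^\infty(x)\to e^{-|x|}/4\pi|x|$ as the spacing tends to $0$.

The resolvent identity and the Fourier representation give $0\le G_a(x)-mC^\infty(mx)\lesssim m$. Also $\int G_a^2\lesssim1$. Hence $G_a(0)-mC^\infty(0)$ and $\int G_a^3-\int(C^\infty)^3$ are $O(m)$.

Periods $y$ with nonzero spatial part contribute $O(m/\epsilon_*)=O(gm^2)$ to $mC(0)$. As $a\to0$, the contribution of the nonzero temporal periods tends to
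$$-\frac T{2\pi}\log(1-e^{-m/T})=\frac T{2\pi}\log_+\frac Tm+O(T)=\frac{T\log_+T}{4\pi}+o(m^2).$$
In the last step the two logarithmic terms differ by $O(m\log m)$ if $T\le m$, and by $O(m^2g|\log g|)$ if $T>m$.

On the centred fundamental cell, $0\le C-C^\infty\lesssim\epsilon_*^{-1}(1+|\log\epsilon_*|)$. By Plancherel, $\int_\Lambda C^2\lesssim\epsilon_*^{-1}$. Therefore
$$0\le\int_\Lambda C^3-\int(C^\infty)^3\lesssim m^2g^2\big(1+\log_+(T/m)\big)\lesssim gm^2,$$
where the last step uses (2). ∎

From now on $a$ denotes the rescaled spacing. Put $q=q_*-\frac12|v|^2$ and $\operatorname{av}=|\Lambda|^{-1}\int_\Lambda$. Relative to the Gaussian measure with covariance $\hbar C$, the measure $\nu_\Lambda$ has density proportional to $e^{-|\Lambda|V/\hbar}$, where
$$V(\psi)=\operatorname{av}\,{:}(P+\sigma R+q+q_\Lambda)(\psi){:}\,.$$

## 3. The ultraviolet estimate

For random tensor fields on $\Lambda$, with $\tau_h$ denoting translation, set
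$$\langle f,f'\rangle=\mathbb E\operatorname{av}(f\cdot f'),\qquad\|f\|_p=(\mathbb E\operatorname{av}|f|^p)^{1/p},\qquad|f|_{s,p}=\|f\|_p+\sup_{h\ne0}\frac{\|\tau_hf-f\|_p}{|h|^s}.$$
We use Hölder's inequality but no Sobolev embedding. This is why the bounds do not depend on the shape of $\Lambda$.

### 3.1 Scales

Let $D=(1-\Delta)^{1/2}$ and $t_*=16/a$, so that $1\le D\le t_*/4$. Integrals in $t$ run over $[1,t_*]$, and a dot denotes $\partial_t$.

Choose a real $\eta\in C_c^\infty(\frac12,1)$ with $\int\eta(s)^2ds/s=1$. Choose a smooth $\vartheta$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
$$J_t=t^{-1/2}\eta(D/t)D^{-1},\qquad\dot C_t=J_t^2,\qquad\theta_t=\vartheta(D/t).$$
Then $\int\dot C_t\,dt=D^{-2}$, $\theta_1=0$ and $\theta_{t_*}=1$. Moreover
$$\theta_tJ_s=\dot\theta_tJ_s=0\quad(s\ge t),\qquad(1-\theta_t)J_s=\dot\theta_tJ_s=0\quad(s\le t/4).\tag{4}$$

The symbols of $\theta_t$, $t\dot\theta_t$, $t^{3/2}J_t$ and $t^3\dot C_t$ are supported at momenta $O(t)$, and their derivatives of order $l$ are $O(t^{-l})$. So each of these operators has the form $\mathsf k=\int_{a\mathbb Z^3}k(h)\tau_h\,dh$, with $k$ independent of the periods and
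$$|k(h)|+t^{-1}|\nabla k(h)|\lesssim_Mt^3(1+t|h|)^{-M}\quad\text{for all }M.\tag{5}$$
Thus $\mathsf k$ is uniformly bounded in every $\|\cdot\|_p$. Also $\theta_t$ fixes constants when $t\ge4$. It follows that, for $0<s\le1$,
$$\|(\tau_h-1)\mathsf kf\|_p\lesssim(t|h|)^s\|f\|_p,\qquad\|(1-\theta_t)f\|_p+\|t\dot\theta_tf\|_p\lesssim t^{-s}|f|_{s,p}.\tag{6}$$

Let $X$ be a standard Brownian motion in $L^2(\Lambda;\mathbb R^n)$, and put $W_t=\sqrt\hbar\int_1^tJ_s\,dX_s$. A process written without a subscript is evaluated at $t_*$. Thus $W$ has covariance $\hbar C$.

Let $c_t$ be the kernel of $\dot C_t$ on $a\mathbb Z^3$. Each component of $W_t$ has covariance $\Gamma_t(h)=\hbar\int_1^t\sum_yc_s(h+y)\,ds$. The sum over temporal periods costs a factor $1+(s\epsilon)^{-1}\le2/\epsilon_*$. Hence
$$|\Gamma_t(h)|\lesssim\frac{gt}{1+t\varrho(h)},\tag{7}$$
where $\varrho(h)$ is the distance of the spatial part of $h$ from $0$ on the torus.

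Wick ordering at scale $t$ gives martingales
$$F_t={:}\nabla P(W_t){:},\qquad A_t={:}\nabla^2P(W_t){:},\qquad B_t=\nabla^3P(W_t).$$
For $p<\infty$, their norms $\|\cdot\|_p$ are $O((gt)^{3/2})$, $O(gt)$ and $O((gt)^{1/2})$ respectively.

Define $\sigma_t$ by $\sigma_1=0$ and $\dot\sigma_t=3\int c_t\Gamma_t^2$. Then $\sigma_{t_*}=\sigma$ and $|\dot\sigma_t|\lesssim g^2/t$.

For any process of the form $Z_t=\int_1^tJ_su_s\,ds$, write
$$Z^\flat_t=\theta_tZ_t=\theta_tZ,\qquad Z_t^\sharp=Z_t-Z_t^\flat .$$
The second expression for $Z^\flat_t$ follows from (4). So $Z^\flat$ is adapted whenever $u$ is, and it is controlled by the final value $Z$.

For $Y_t=-\int_1^t\dot C_sF_s\,ds$, (4)–(6) give
$$|Y|_{1/3,p}\lesssim g^{3/2},\qquad\|t\dot Y_t^\flat\|_p+\|Y_t^\sharp\|_p\lesssim g^{3/2}t^{-1/2}\qquad(p<\infty).\tag{8}$$

### 3.2 Three cancellations

Define the following fields. Products are pointwise, with one index contracted.
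$$\xi_t^1=tB_t\dot Y_t^\flat,\qquad\xi^2_t=t^{1/2}\big(A_t(\dot C_tF_t)-\dot\sigma_tR''W_t\big),\qquad\xi_t^3=t\big(A_t(\dot C_tA_t)-\dot\sigma_tR''\big).$$

**Lemma 3.** *For $0<s\le\frac23$, $p>1$ and any random field $f$, we have $|\langle\xi^i_t,f\rangle|\lesssim g^2t^{-s}|f|_{s,p}$.*

*Proof.* Write $\xi=\xi_t^i$. Hölder's inequality gives $\|\xi\|_{p'}\lesssim g^2$ for all $p'<\infty$. We claim that
$$\|\theta_r\xi\|_{p'}\lesssim g^2(r/t)^{3/4}\qquad(1\le r\le t).\tag{9}$$
The lemma then follows from (6) and the identity
$$\langle\xi,f\rangle=\langle(1+\theta_t)\xi,(1-\theta_t)f\rangle+2\int_1^t\langle\theta_r\xi,\dot\theta_rf\rangle\,dr .$$
By stationarity and Gaussian hypercontractivity, it suffices to prove (9) for $p'=2$. We treat the Wiener chaoses separately.

*Chaos of order at least two.* Apart from counterterms, each component of $\xi$ is a superposition of fields
$$t^{-d/2}M_1(W_t(x))\,M_2(W_{t'}(x+h)),\qquad t'\le t .$$
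Here $M_1,M_2$ are Wick monomials of total degree $d\in\{4,5\}$. By (4) and (5), the absolute value of the weight in $(t',h)$ integrates every power of $1+t|h|$ to $O(1)$.

Consider the part of such a field in chaos of order at least two. In Wick's formula for its covariance between $x$ and $x'$, at least two lines join $\{x,x+h\}$ to $\{x',x'+h\}$. By (7), this covariance is
$$\lesssim g^4(1+t|h|)^2\big(1+t\varrho(x-x')\big)^{-3/2}.$$
The average of $(1+t\varrho)^{-3/2}$ over any spatial square of side $1/r$ is $O((r/t)^{3/2})$. Integrating against the kernel of $\theta_r^2$, and then using Minkowski's inequality in $(t',h)$, gives (9) for this part.

*Chaos of order zero and one.* The field $\xi^1$ has no such part. Let $P_{iklm}$ be the fourth derivatives of $P$, so that $R''_{ij}=\frac16\sum_{klm}P_{iklm}P_{jklm}$. Wick's formula gives
$$\mathbb E\,A_t(x)A_t(x+h)=3\Gamma_t(h)^2R''.$$
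So $\xi^3$, which is even, has mean zero.

Likewise, the first-chaos part of $A_t(x)F_t(x+h)$ is $3\Gamma_t(h)^2R''W_t(x+h)$. So the first-chaos part of the odd field $\xi^2$ is
$$3t^{1/2}R''\int c_t(h)\Gamma_t(h)^2(\tau_h-1)W_t\,dh .$$
By (6), $\|(\tau_h-1)\theta_rW_t\|_2\lesssim r|h|(gt)^{1/2}$. This part therefore contributes $O(g^{5/2}r/t)$ to (9). ∎

### 3.3 The variational problem

The Boué–Dupuis formula ([BD]; see [BG, §2]) states that
$$-\frac\hbar{|\Lambda|}\log\mathbb Ee^{-|\Lambda|f(W)/\hbar}=\inf_u\Big\{\mathbb Ef(W+Z)+\frac12\int\|u_t\|_2^2\,dt\Big\},\qquad Z_t=\int_1^tJ_su_s\,ds .$$
The infimum is over progressively measurable $u$. The formula applies when $f$ has polynomial growth and $e^{-|\Lambda|f(W)/\hbar}$ lies in $L^p$ for some $p>1$.

Let $\mathcal F(u)$ be the expression in braces for $f=V$. On a fixed lattice $V$ grows quartically. So we need only consider drifts with $\int\|u_t\|_2^2\,dt+\|Z\|_4<\infty$, also when a Lipschitz function is added to $V$. For such $u$ define
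$$w_t=u_t+J_t(F_t+A_tZ_t^\flat),\qquad\zeta=\int J_tw_t\,dt,$$
$$H^2=\int\|w_t\|_2^2\,dt,\qquad N^4=g+\|Z\|_4^4+H^2.$$
The corresponding functional of the Gaussian model with potential $q_*$ is
$$\mathcal F^0(w)=\langle q''W,\zeta\rangle+\mathbb E\operatorname{av}q(\zeta)+\tfrac12H^2 .$$

**Proposition 4.** *Uniformly in $u$,*
$$\mathcal F(u)=e_\Lambda+\mathbb E\operatorname{av}P(Z)+\mathcal F^0(w)+o(1)N^4,$$
*where the constant $e_\Lambda$ is*
$$e_\Lambda=\int\Big(-\tfrac12\|J_tF_t\|_2^2+\langle A_t\dot Y_t^\flat,Y_t^\sharp\rangle-\langle A_t(\dot C_tF_t),Y_t^\flat\rangle\Big)dt .$$
*In addition, for every matrix $\mathsf M$ of norm $O(1)$,*
$$\|D\zeta\|_2\le H,\qquad\|Z-\zeta\|_2\lesssim gN,\qquad|\langle\mathsf MW,\zeta\rangle|\lesssim g^{1/2}H.\tag{10}$$

*Proof.* We repeatedly use the following rule. If $M$ is one of our martingales, and $G$ is adapted and absolutely continuous with $G_1=0$, then
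$$\langle M,G\rangle=\int\langle M_t,\dot G_t\rangle\,dt .$$
This follows from Fubini's theorem and conditioning.

*Step 1: bounds on the drift.* Let $K_t=Z_t-Y_t$. Then
$$\dot K_t=J_tw_t-\dot C_t(A_tZ_t^\flat),\qquad\|\dot C_t(A_tZ_t^\flat)\|_2\lesssim gt^{-2}N .$$
Together with (8), this gives the second bound in (10). The first bound is Cauchy–Schwarz in each Fourier mode. The third follows from the rule, since $|\langle\mathsf MW_t,J_tw_t\rangle|\lesssim g^{1/2}t^{-1}\|w_t\|_2$.

Since $Y$ lies in the third chaos, the rule also gives $|\langle\mathsf MW,Z-\zeta\rangle|\lesssim g^{3/2}N$. Using $g\le N^4$, $H\le N^2$ and Lemma 2, we obtain
$$\mathbb E\operatorname{av}\,{:}(q+q_\Lambda)(W+Z){:}=\langle q''W,\zeta\rangle+\mathbb E\operatorname{av}q(\zeta)+o(1)N^4 .\tag{11}$$

Put $\bar N=N+N^2$. By (6) and Cauchy–Schwarz in $t$, $|K|_{8/9,2}\lesssim\bar N$. Also $\|K\|_4\lesssim N$. Hölder interpolation gives $|K|_{2/3,16/7}\lesssim\bar N$. With (4), (6) and (8), it follows that
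$$\|t\dot K_t^\flat\|_{16/7}\lesssim t^{-2/3}\bar N,\qquad\|K_t^\sharp\|_2\lesssim t^{-1}\bar N,\qquad\|Z_t^\flat\|_4\lesssim N,$$
$$|Z_t^\flat|_{1/3,16/7}\lesssim\bar N,\qquad|(Z_t^\flat)^{\otimes2}|_{1/3,16/11}\lesssim N\bar N .$$

*Step 2: an exact identity.* By Taylor's formula, $\mathbb E\operatorname{av}\,{:}(P+\sigma R)(W+Z){:}$ equals $\mathbb E\operatorname{av}P(Z)$ plus the sum of the four left sides below:
$$\begin{aligned}
\langle F,Z\rangle&=\int\langle F_t,J_tu_t\rangle\,dt,\\
\tfrac12\langle A,Z^{\otimes2}\rangle&=\int\Big(\langle A_tZ_t^\flat,J_tu_t\rangle+\langle A_t\dot Z_t^\flat,Z_t^\sharp\rangle\Big)dt,\\
\tfrac16\langle B,Z^{\otimes3}\rangle&=\tfrac12\int\langle B_t\dot Z_t^\flat,(Z_t^\flat)^{\otimes2}\rangle\,dt,\\
\sigma\langle R''(W+\tfrac12Z),Z\rangle&=\int\Big(\dot\sigma_t\langle R''(W_t+\tfrac12Z_t^\flat),Z_t^\flat\rangle+\sigma_t\langle R''(W_t+Z_t^\flat),\dot Z_t^\flat\rangle\Big)dt .
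\end{aligned}$$
The second line is the rule with $G_t=Z_t^\flat\otimes Z_t-\frac12(Z_t^\flat)^{\otimes2}$. The last two use $G_t=(Z_t^\flat)^{\otimes3}$ and $G_t=\sigma_tZ^\flat_t$.

Now complete the square:
$$\langle F_t+A_tZ_t^\flat,J_tu_t\rangle+\tfrac12\|u_t\|_2^2=\tfrac12\|w_t\|_2^2-\tfrac12\|J_t(F_t+A_tZ_t^\flat)\|_2^2 .$$
Expand the last norm and collect terms. Then $\mathcal F(u)$ equals the left side of (11) plus
$$e_\Lambda+\mathbb E\operatorname{av}P(Z)+\tfrac12H^2+\int(I_1+\dots+I_6)\,\frac{dt}t .$$
With the subscript $t$ omitted on all processes, the remainders are
$$\begin{aligned}
I_1&=\langle A\,t\dot Y^\flat,K^\sharp\rangle+\langle A\,t\dot K^\flat,Y^\sharp+K^\sharp\rangle, & I_4&=-t^{1/2}\langle\xi^2,K^\flat\rangle,\\
I_2&=\tfrac12\langle B\,t\dot K^\flat+\xi^1,(Z^\flat)^{\otimes2}\rangle, & I_5&=-\tfrac12\langle\xi^3,(Z^\flat)^{\otimes2}\rangle,\\
I_3&=\sigma_t\langle R''W,t\dot K^\flat\rangle+\sigma_t\langle R''Z^\flat,t\dot Z^\flat\rangle, & I_6&=-\tfrac t2\langle AZ^\flat,\dot C(AZ^\flat)-(\dot CA)Z^\flat\rangle .
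\end{aligned}$$
In $I_3$ and $e_\Lambda$ we used that the first and third chaoses are orthogonal.

*Step 3: the remainders.* For $I_6$, note that
$$\dot C(AZ^\flat)-(\dot CA)Z^\flat=\int c_t(h)\,(\tau_hA)(\tau_hZ^\flat-Z^\flat)\,dh .$$
Apply Lemma 3 to the terms containing some $\xi^i$, and Hölder's inequality to the others. The Gaussian polynomials are needed only in finite $L^p$ norms, because $\frac7{16}+\frac12<1$. Step 1 gives
$$\begin{aligned}
|I_1|&\lesssim gt^{-1/6}\bar N^2, & |I_4|&\lesssim g^2t^{-1/6}\bar N,\\
|I_2|&\lesssim g^{1/2}t^{-1/6}N^2\bar N+g^2t^{-1/3}N\bar N,\qquad & |I_5|&\lesssim g^2t^{-1/3}N\bar N,\\
|I_3|&\lesssim g^2t^{-1/6}(\log t)\,N\bar N, & |I_6|&\lesssim g^2t^{-1/3}N\bar N .
\end{aligned}$$
Since $g^{1/4}\le\min(1,N)$, we have $g^{1/4}\bar N\le2N^2$. Hence $\int\sum_i|I_i|\,dt/t\lesssim g^{1/4}N^4$. ∎

The next lemma supplies trial drifts.

**Lemma 5.** *Let $w^0$ be progressively measurable, with all moments of $\int\operatorname{av}|w^0_t|^2dt$ finite. Put $\zeta^0=\int J_tw_t^0\,dt$. For small $g$ there is a drift $u$ with*
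$$\|Z-\zeta^0\|_4+\Big(\int\|w_t-w_t^0\|_2^2\,dt\Big)^{1/2}\lesssim g^{1/2}\big(g+\|\zeta^0\|_4\big).$$

*Proof.* Truncate pointwise: $\tilde A_t=A_t\mathbf 1\{|A_t|\le g^{1/2}t^{3/2}\}$. Solve
$$\dot Z_t=J_tu_t,\qquad u_t=w_t^0-J_t(F_t+\tilde A_t\theta_tZ_t),\qquad Z_1=0.$$
This is a linear ODE with bounded adapted coefficients, so $\|Z\|_4<\infty$.

We have $Z-\zeta^0=Y-\int\dot C_t(\tilde A_tZ_t^\flat)\,dt$. Hence $\|Z-\zeta^0\|_4\lesssim g^{3/2}+g^{1/2}\|Z\|_4$, which gives the first bound for small $g$.

Next, $\|A_t-\tilde A_t\|_4\le g^{-1/2}t^{-3/2}\|A_t\|_8^2\lesssim g^{3/2}t^{1/2}$. So $w_t-w_t^0=J_t((A_t-\tilde A_t)Z_t^\flat)$ has $\|\cdot\|_2$-norm $O(g^{3/2}t^{-1}\|Z\|_4)$. This gives the second bound. ∎

Define the nonnegative quantity
$$\mathcal E(u)=\mathbb E\operatorname{av}\big(U(Z)-\min U\big)+\tfrac12\|\nabla\zeta\|_2^2+\|Z-\zeta\|_2 .$$

**Proposition 6.** *Uniformly over Lipschitz functions $\mathcal G$ of the field,*
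$$\frac\hbar{|\Lambda|}\log\nu_\Lambda\big(e^{|\Lambda|\mathcal G/\hbar}\big)\le\sup_u\big\{\mathbb E\,\mathcal G(W+Z)-\tfrac12\mathcal E(u)\big\}+o(1).$$

*Proof.* Let $\mathcal A=\mathbb E\operatorname{av}(P+q)(Z)+\frac12H^2-\min U$. Proposition 4 and (10) give
$$\mathcal F(u)=e_\Lambda+\min U+\mathcal A+o(1)(1+N^4),\qquad\mathcal A\ge\mathcal E-o(1)(1+N^4).$$
Positivity of $P$ also gives $\mathcal A\ge c(1+N^4)-c'$ with $c>0$. Combine the two lower bounds on $\mathcal A$ with weights $1-\varepsilon$ and $\varepsilon$, where $\varepsilon\to0$ slowly enough to absorb the errors. Uniformly in $u$,
$$\mathcal F(u)\ge e_\Lambda+\min U+\tfrac12\mathcal E(u)-o(1).$$

Now take a constant $v\in\mathcal M$ and $w_t^0=J_tv$. Then $\zeta^0=v$ and $\int\|w^0_t\|_2^2dt=|v|^2$. Lemma 5 gives $\inf\mathcal F\le e_\Lambda+\min U+o(1)$.

Apply the Boué–Dupuis formula to $V$ and to $V-\mathcal G$, and subtract. ∎

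## 4. Existence and order

We use two standard facts about the nearest-neighbour measures $\nu_\Lambda$. These measures are reflection positive across planes that bisect bonds.

*Chessboard estimate* [FILS]. Tile $\Lambda$ by $k$ congruent boxes, with one box or an even number of boxes in each direction. Let $f\ge0$ depend on the field in one box, and let $f_S$ be its image in the box $S$ under successive reflections. For any set $\mathcal P$ of boxes,
$$\nu_\Lambda\Big(\prod_{S\in\mathcal P}f_S\Big)\le\nu_\Lambda\Big(\prod_{\text{all }S}f_S\Big)^{|\mathcal P|/k}.\tag{12}$$

*Gaussian domination* [FSS]. Under (1), the expectation of $\exp\int h\cdot\nabla_0\Phi$ is at most $\exp\frac12\int|h|^2$. In the original units this implies
$$\|\Phi(x_0,f)-\Phi(x_0',f)\|_{L^p}\le c_p(|x_0-x_0'|+a)^{1/2}\|f\|_{L^2}.\tag{13}$$

In rescaled units, choose $b\in(\frac12,1]\cap\epsilon2^{\mathbb Z}$. Tile $\Lambda$ by *blocks* $\Box$, which are translates of $[0,\min(b,\epsilon))\times[0,b)^2$. Write $\psi_\Box$ for the average of $\psi$ over $\Box$.

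### Proof of Proposition 1

For fixed $Q$ and $T$, (2) holds with $q_*=0$ as $m\to\infty$. Fix one large $m$.

Let $f$ be supported in one block and have mean square at most $1$ there. Let $\tilde f$ be its extension to $\Lambda$ by reflections. For $\mathcal G=\operatorname{av}(\tilde f\cdot\psi)$ we have $\mathbb E\mathcal G(W+Z)\le\|Z\|_2\le c+\frac12\mathcal E$. Proposition 6 and (12) give
$$\nu_\Lambda\big(e^{\pm\hbar^{-1}\int f\cdot\psi}\big)\le e^{c'|\Box|/\hbar}.$$
Hence $\|\int f\cdot\Phi\|_{L^p}\le c\|f\|_{L^2}$ for space-time test functions supported in a fixed compact set, uniformly in $a$ and $L$. By (13), the same bound holds for the sharp-time fields.

A diagonal argument on a countable dense set of pairs $(x_0,f)$ now gives a convergent subsequence. The same bounds give convergence for all $(x_0,f)$, joint convergence of time integrals, and continuity of the limit in every $L^p$. The lattice symmetries and reflection positivity pass to the limit. Invariance under all translations follows by continuity. ∎

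### Proof of Theorem B.2

The compact semialgebraic set $\mathcal M$ has finitely many components. Fix $\delta>0$ such that distinct components are more than $4\delta$ apart.

A *plaquette* $S$ is a spatial $2\times2$ array of blocks. There are four tilings of $\Lambda$ by plaquettes, and each plaquette belongs to one of them. Put
$$d_S(\psi)=\min_{v\in\mathcal M}\max_{\Box\subset S}|\psi_\Box-v| .$$
This function is Lipschitz and invariant under the reflections of $S$.

*Step 1: an exponential bound.* By the triangle inequality and the Poincaré inequality on $S$,
$$d_S(W+Z)\lesssim\sum_{\Box\subset S}|W_\Box|+\frac1{|S|}\int_S\Big(\operatorname{dist}(Z,\mathcal M)+|Z-\zeta|+|\nabla\zeta|\Big).$$
Here $\mathbb E|W_\Box|^2\le n\hbar/|\Box|\lesssim g$. For every $\delta'>0$ there is $M'$ such that $\operatorname{dist}(z,\mathcal M)\le\delta'+M'(U(z)-\min U)$ and $|\nabla\zeta|\le\delta'+M'|\nabla\zeta|^2$.

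Let $\bar d$ be the mean of $d_S$ over one tiling. It follows that, for some $M=M(\delta)$ and all small $g$,
$$\mathbb E\,\bar d(W+Z)\le\delta/2+M\mathcal E(u).$$
For $\mathcal G=(\bar d-\delta)/2M$, the right side in Proposition 6 is therefore eventually negative.

Now apply (12) within each tiling, and Hölder's inequality across the four tilings. Since $|S|/\hbar\ge1/(2g)$, we obtain, with $\kappa=1/(16M)$,
$$\nu_\Lambda\Big(\exp\frac\kappa g\sum_{S\in\mathcal P}(d_S-\delta)\Big)\le1\quad\text{for every set $\mathcal P$ of plaquettes.}\tag{14}$$
By Fatou's lemma, (14) also holds in the thermal state $\nu$, for finite $\mathcal P$.

*Step 2: conditioning.* Consider only the plaquettes of one time layer, indexed by $\mathbb Z^2$. Let $\mathcal I$ be the $\sigma$-algebra of events invariant under spatial translations by $b\mathbb Z^2$. We claim that (14) holds almost surely for $\nu(\,\cdot\mid\mathcal I)$.

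Let $f$ be the minimum of the exponential in (14) and a positive constant. Let $f_r$ be the mean of the translates of $f$ over an $r\times r$ square. In the expansion of $f_r^k$, all but a fraction $O(r^{-2})$ of the terms involve disjoint translates of $\mathcal P$, and (14) applies to their union.

The ergodic theorem then gives $\nu\big(\nu(f\mid\mathcal I)^k\big)\le1$ for all $k$. Hence $\nu(f\mid\mathcal I)\le1$. Removing the truncation proves the claim.

*Step 3: the Peierls argument.* Call $S$ *good* if $d_S\le2\delta$, and *bad* otherwise. Given $\mathcal I$, any $k$ plaquettes are all bad with probability at most $e^{-\kappa\delta k/g}$.

We apply the Peierls count of $*$-connected bad paths and circuits. For small $g$, the good plaquettes almost surely have exactly one infinite cluster. It contains a given plaquette with conditional probability at least $1-o(1)$.

Neighbouring plaquettes share a block. So along this cluster, the minimisers $v$ in the definition of $d_S$ all lie in one component $\mathcal K$ of $\mathcal M$. The random component $\mathcal K$ is $\mathcal I$-measurable.

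By Jensen's inequality, $\nu(d_S\mid\mathcal I)\le\delta$. By the ergodic theorem, $\bar\Phi/m=\nu(\psi_\Box\mid\mathcal I)$. Therefore, almost surely,
$$\operatorname{dist}(\bar\Phi/m,\operatorname{conv}\mathcal K)\le\nu\big(\operatorname{dist}(\psi_\Box,\mathcal K)\mid\mathcal I\big)\le\delta+o(1)\operatorname{diam}\mathcal M .$$
Since $\delta$ is arbitrary, the proof is complete. ∎

## 5. Generation of the thermal mass

Assume from now on that $q_*$ is positive definite and $T\ge m$. Then $\epsilon\le1$ and $|\Lambda|/\hbar=L_1L_2/g$.

Let $\mathcal Z(L_1,L_2)$ be the Lebesgue integral of the exponential in (3). Let $\mathcal Z^0$ and $\nu_\Lambda^0$ be the partition function and the Gaussian measure obtained by replacing $\mathcal V$ with $q_*$. For a bounded function $f$ of the spatial variable, put
$$\varphi(f)=g^{-1/2}\epsilon^{-1}\int_\Lambda f\cdot\psi .$$
This is the time-averaged field of Theorem B.1.

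### 5.1 Tori of fixed size

Set $e_\Lambda'=\mathbb E(\mathcal V-q_*)(W(0))$.

**Lemma 7.** *For each fixed bounded $f$,*
$$-\frac g{L_1L_2}\log\frac{\mathcal Z\,\nu_\Lambda(e^{\varphi(f)})}{\mathcal Z^0\,\nu^0_\Lambda(e^{\varphi(f)})}=e_\Lambda+e'_\Lambda+o(g).$$

*Proof.* Put $\mathcal F_f=\mathcal F-g^{1/2}\langle f,Z\rangle$ and $\mathcal F_f^0=\mathcal F^0-g^{1/2}\langle f,\zeta\rangle$. By the Boué–Dupuis formula, the left side equals $e'_\Lambda+\inf\mathcal F_f-\inf\mathcal F_f^0$. Proposition 4 and (10) give
$$\mathcal F_f(u)=e_\Lambda+\mathbb E\operatorname{av}P(Z)+\mathcal F_f^0(w)+o(1)N^4 .$$

*Lower bound.* Since $q_*$ is positive definite, (10) gives $\mathcal F_f^0(w)\ge cH^2-c'g$ with $c>0$. In particular $\inf\mathcal F_f^0=O(g)$, and
$$N^4\lesssim\mathbb E\operatorname{av}P(Z)+\mathcal F_f^0(w)+(c'+1)g .$$
Hence $\inf\mathcal F_f\ge e_\Lambda+\inf\mathcal F_f^0-o(g)$.

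*Upper bound.* The functional $\mathcal F_f^0$ is coercive and quadratic on the Hilbert space of adapted processes. Its quadratic part does not mix Wiener chaoses, and its linear part involves only orders $0$ and $1$. So its unique minimiser $w^0$ lies in these two chaoses, and $\int\|w^0_t\|_2^2dt\lesssim g$.

The first-chaos problem is translation invariant. Thus $\zeta^0$ is the sum of a stationary centred Gaussian field and the mean $g^{1/2}(q_*''-\Delta)^{-1}f$. It follows that $\|\zeta^0\|_4\lesssim g^{1/2}$.

The drift of Lemma 5 then satisfies $\|Z\|_4^4\lesssim g^2$, $N^4\lesssim g$ and $\mathcal F_f^0(w)=\inf\mathcal F^0_f+O(g^2)$. This gives the upper bound. ∎

The constants $e_\Lambda$ and $e_\Lambda'$ diverge as $a\to0$. However, their sum hardly depends on the spatial periods.

**Lemma 8.** *If $\Lambda$ and $\tilde\Lambda$ differ only in their spatial periods, then $e_{\tilde\Lambda}+e'_{\tilde\Lambda}=e_\Lambda+e'_\Lambda+o(g)$.*

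*Proof.* Let $\chi_t=\tilde\Gamma_t-\Gamma_t$, viewed as a function on $a\mathbb Z^3$, and let $\chi=\chi_{t_*}(0)$. We first show that
$$|\chi|\lesssim g,\qquad|\chi_t(h)-\chi|\lesssim gt^{-1}(1+t|h|)^2 .\tag{15}$$
Only periods $y$ with nonzero spatial part contribute to $\chi_t$, and these satisfy $|y|\ge4$. For $|h|\le1$, (5) therefore gives $|\dot\chi_t(h)|+|\nabla\dot\chi_t(h)|\lesssim gt^{-2}$. This proves (15) in that range. For $|h|>1$, use (7).

Changing the variance in the Wick-ordered expression of Lemma 2 by $\chi$ gives
$$e'_{\tilde\Lambda}-e'_\Lambda=\tfrac12\chi\operatorname{tr}(\sigma R''+q_\Lambda'')+O(\chi^2)=\tfrac12\chi\,\sigma\operatorname{tr}R''+o(g).$$

By Wick's formula, the first term of $e_\Lambda$ is $-\frac12\operatorname{tr}R''\iint c_t\Gamma_t^3\,dh\,dt$. Recall that $\sigma=3\iint c_t\Gamma_t^2\,dh\,dt$. So the change of this first term, added to $\frac12\chi\sigma\operatorname{tr}R''$, equals
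$$-\tfrac12\operatorname{tr}R''\iint c_t\big[3\Gamma_t^2(\chi_t-\chi)+3\Gamma_t\chi_t^2+\chi_t^3\big]\,dh\,dt .$$
By (5), (7) and (15), this is $O(g^3\int t^{-2}dt)=O(g^3)$.

The other two terms of $e_\Lambda$ are superpositions of the expectations
$$\mathbb E\big[F_s(h)\cdot A_t(0)F_r(h')\big]=\mathrm{const}\cdot\Gamma_s(h)\,\Gamma_r(h')\,\Gamma_{\min(s,r)}(h-h')^2,$$
with $t/4\le s\le t$ and $1\le r\le t$. The weights do not depend on the periods. By (5), their absolute values, integrated over $s,h,h'$ against $(1+t|h|+r|h'|)^2$, are $O(t^{-3}r^{-3})\,dr\,dt$.

Replace $\Gamma$ by $\tilde\Gamma$ one factor at a time. By (7) and (15), the product changes by $O\big(g^4tr^2(1+t|h|+r|h'|)^2\big)$. The total change is $O(g^4\int t^{-2}\log t\,dt)=O(g^4)$. ∎

Define
$$\mathcal S(s,s')=2\log\mathcal Z(s,s')-\log\mathcal Z(2s,s'),$$
and define $\mathcal S^0$ in the same way from $\mathcal Z^0$. Terms proportional to the area cancel in $\mathcal S$. So Lemmas 7 and 8 show that, for bounded spatial periods,
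$$\mathcal S(s,s')=\mathcal S^0(s,s')+o(1),\qquad\log\nu_\Lambda(e^{\varphi(f)})=\log\nu_\Lambda^0(e^{\varphi(f)})+o(1).\tag{16}$$

### 5.2 From one torus to all larger tori

We have $\mathcal Z(s,s')=\mathcal Z(s',s)=\operatorname{Tr}\mathsf T^{s/a}$, where $\mathsf T$ is the transfer operator in the direction $x_1$ with cross-section $s'$. It is a positive trace-class operator with a positive kernel.

Divide $\mathsf T$ by its largest eigenvalue. Write its eigenvalues as $e^{-aE_i(s')}$, with $0=E_0<E_1\le\cdots$, and put
$$r(s,s')=\sum_{i\ge1}e^{-sE_i(s')}.$$

The next lemma is the purity bootstrap of [O]. We include its short proof.

**Lemma 9.** *Suppose that $72\,\mathcal S(s_0,2s_0)\le e^{-\gamma s_0}$ with $\gamma>0$. Then for every $s=2^ks_0$, $k\ge0$,*
$$r(s,2s)\le e^{-\gamma s},\qquad r(s,4s)\le e^{-\gamma s},\qquad E_1(2s)\ge\gamma .$$

*Proof.* We have $\mathcal S(s,s')=2\log(1+r(s,s'))-\log(1+r(2s,s'))$. Also $r(2s,s')$ is at most both $r(s,s')$ and $r(s,s')^2$. Hence $0\le\log(1+r)\le\mathcal S\le2r$. If $\mathcal S(s,s')\le1$, it follows that
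$$r(s,s')\le2\,\mathcal S(s,s'),\qquad\mathcal S(2s,s')\le8\,\mathcal S(s,s')^2 .\tag{17}$$
The symmetry of $\mathcal Z$ gives the identity
$$\mathcal S(s,4s)+2\,\mathcal S(2s,s)=2\,\mathcal S(s,2s)+\mathcal S(2s,2s).$$

Let $\alpha=\mathcal S(s,2s)\le\frac1{72}$. By (17), $\mathcal S(2s,2s)\le\alpha$. The identity then gives $\mathcal S(s,4s)\le3\alpha$. By (17) again, $\mathcal S(2s,4s)\le72\alpha^2$.

By induction, $72\,\mathcal S(s,2s)\le e^{-\gamma s}$ for all $s=2^ks_0$. The claims follow from $r(s,2s)\le2\alpha$, $r(s,4s)\le6\alpha$ and $e^{-sE_1(2s)}\le r(s,2s)$. ∎

### 5.3 Proof of Theorem B.1

*Step 1: the initial torus.* Fix $0<\gamma<\gamma'<\omega$. In the Gaussian model, $1+r^0(s,2s)=\prod(1-e^{-sE})^{-1}$. The product runs over the eigenvalues $\omega_i^2$ of $q_*''$ and the momenta $p$ of the cross-section. Here
$$\cosh(aE)=1+\tfrac12a^2(\omega_i^2+\hat p^2),$$
where $\hat p^2$ is the symbol of $-\Delta$.

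For small $a$ we have $E\ge\max(\gamma',c|p|)$. Since $\epsilon\le1$,
$$\sum e^{-sE}\le e^{-(s-1)\gamma'}\sum e^{-c|p|}\lesssim se^{-\gamma's}.$$
So there is a fixed $\bar s\ge4$ with $144\,\mathcal S^0(s,2s)\le e^{-\gamma s}$ for $s\ge\bar s$.

Choose $s_0\in[\bar s,2\bar s)\cap\epsilon2^{\mathbb Z}$. By (16), the hypothesis of Lemma 9 holds for all sufficiently late terms of the sequence (2), uniformly in small $a$.

*Step 2: exponential mixing.* Let $s=2^ks_0$. Let $O$ satisfy $|O|\le1$ and depend on the field in a strip of width $l\le s$ in the direction $x_1$.

Inserting $O$ into $\mathsf T^{l/a}$ gives an operator $\hat O$ whose kernel is dominated by that of $\mathsf T^{l/a}$. So $\|\hat O\|\le1$. Let $\Omega$ be the normalised top eigenvector. For $L_1\ge2s$,
$$\nu_{L_1,s'}(O)=\frac{\operatorname{Tr}\hat O\,\mathsf T^{(L_1-l)/a}}{1+r(L_1,s')},\qquad\text{so}\qquad|\nu_{L_1,s'}(O)-(\Omega,\hat O\Omega)|\le2r(s,s').\tag{18}$$

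Take $L_1=s'=2s$, and two such observables in fixed strips at distance $d$. Since $E_1(2s)\ge\gamma$,
$$\big|(\Omega,\hat O_1\mathsf T^{d/a}\hat O_2\Omega)-(\Omega,\hat O_1\Omega)(\Omega,\hat O_2\Omega)\big|\le e^{-\gamma d}.$$
The error in (18) vanishes as $s\to\infty$. So in every thermal state, in rescaled units,
$$|\mathrm{Cov}_\nu(O_1,O_2)|\le e^{-\gamma d}\|O_1\|_\infty\|O_2\|_\infty$$
for bounded continuous cylinder functions. By approximation it holds for all bounded observables of the two half-spaces. Thus $\liminf\mu(\nu)/m\ge\omega$.

*Step 3: the Gaussian limit.* Let $|O|\le1$ depend on the field in a fixed bounded region. Use (18) to double the first period, and then the second. For large $s$,
$$|\nu_{2s,2s}(O)-\nu_{4s,4s}(O)|\le4r(s,2s)+4r(s,4s)\le8e^{-\gamma s}.$$
Summing over doublings shows that all larger square tori give the same expectation up to $O(e^{-\gamma s})$.

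Take $O=e^{i\varphi(f)}$, with $f$ bounded and compactly supported. On tori of bounded size, the convergence of Laplace transforms in (16) gives $\nu_\Lambda(O)-\nu_\Lambda^0(O)\to0$. Under $\nu^0_\Lambda$, the field $\varphi$ is the two-dimensional lattice Gaussian field with covariance $(q_*''-\Delta)^{-1}$.

Pass to the limit along (2) with $s$ bounded, and then let $s\to\infty$. This proves the stated convergence.

*Step 4: the upper bound on the mass.* Let $f$ be supported in $\{x_1>0\}$, and let $O$ be a bounded continuous real function of $\varphi(f)$. Let $\phi(d)$ be the covariance between the reflection of $O$ in $\{x_1=0\}$ and the translate of $O$ by $d\ge0$.

Reflection positivity gives $\phi\ge0$ and $\phi(k)^2\le\phi(k-1)\phi(k+1)$. If $\phi(1)>0$, then $\phi(k)\ge\phi(0)(\phi(1)/\phi(0))^k$, and so
$$\mu(\nu)/m\le\log\big(\phi(0)/\phi(1)\big).$$

In the limiting Gaussian field, take $f$ to be a nonzero nonnegative function times an eigenvector of $q_*''$ with eigenvalue $\omega^2$. For the observable $\varphi(f)$ itself, $\phi$ is the Laplace transform of a positive measure whose support begins at $\omega$. Translating $f$ far to the right brings $\log(\phi(0)/\phi(1))$ arbitrarily close to $\omega$.

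The same then holds for a bounded continuous truncation $O$ of $\varphi(f)$. For this $O$, Step 3 shows that $\phi(0)$ and $\phi(1)$ converge to their Gaussian values. Hence $\limsup\mu(\nu)/m\le\omega$. ∎
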